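\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Thm}{Theorem}
\newtheorem{cor}[Thm]{Corollary}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lm}[Thm]{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathbb H}\newcommand{\D}{\mathbb D}
\newcommand{\Qb}{\overline{\Q}}\newcommand{\G}{\Gamma}\newcommand{\g}{\gamma}
\newcommand{\cF}{\mathcal F}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\im}{Im}

\title{A converse to the Manin--Drinfeld theorem}
\author{Claude}
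\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finite-index subgroup $\G$ of $\PSL_2(\Z)$ is a congruence
subgroup if and only if every $\G\cap\G(N)$ satisfies the conclusion of the
Manin--Drinfeld theorem. In fact, the modular units on all these groups together
are finitely generated modulo congruence units. We then treat nonarithmetic
Fuchsian groups with a modular embedding, which occur in triangle groups and
Veech groups. There the cuspidal subgroup has asymptotically maximal rank in
every $\ell$-power congruence tower.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

Let $\G$ be a noncocompact Fuchsian group of finite covolume, with $h(\G)$ cusps,
and let $X_\G$ be the compactification of $\G\backslash\h$. The cuspidal divisors
of degree zero generate a subgroup $C(\G)$ of the Jacobian of $X_\G$. The
relations among them are the divisors of \emph{modular units}, the modular
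functions without zeros or poles in $\h$. If $U(\G)$ is the group of units modulo
constants, then
\begin{equation}\label{rank}
\rank C(\G)+\rank U(\G)=h(\G)-1.
\end{equation}
Manin \cite{Ma} and Drinfeld \cite{Dr} proved that $C(\G)$ is finite when $\G$ is
a congruence subgroup of $\G(1)=\PSL_2(\Z)$.

For which other groups is $C(\G)$ finite? There are analytic criteria due to
Scholl \cite{Sch}, Murty and Ramakrishnan \cite{MR}, Banerjee and Merel
\cite{BM1}, and Burrin \cite{Bu}. The last of these shows that $C(\G)$ is finite
if the Rademacher symbols of $\G$ are rational. Such criteria are hard to test,
and examples go both ways. Finiteness holds for the Fermat curves \cite{Ro}. It
fails for some related covers \cite[p.~198]{KL}, for the fifth Heisenberg curve
\cite{BM2}, and for some Teichm\"uller curves \cite{KuMu}.

The Fermat curves, and all groups with one cusp, show that finiteness of $C(\G)$
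alone does not make $\G$ a congruence subgroup. The theorem of Manin and Drinfeld,
however, applies to all $\G\cap\G(N)$ at once, and in this form it has a converse.
Write $\G^c$ for the smallest congruence subgroup containing $\G$, and call a unit
\emph{congruence} if it is invariant under some $\G(N)$.

\begin{Thm}\label{thm:1}
Let $\G$ be a subgroup of finite index in $\PSL_2(\Z)$. The group
$\bigcup_N U(\G\cap\G(N))$ is finitely generated modulo congruence units. If $N$
is divisible by all the cusp widths of $\G$, then
$$
\rank C(\G\cap\G(N))=([\G^c:\G]-1)\,h(\G(N))-O_\G(1).
$$
In particular, $\G$ is a congruence subgroup if and only if $C(\G\cap\G(N))$ is
finite for every $N$.
\end{Thm}

The main term is the largest rank that the Manin--Drinfeld theorem permits. The
Fermat curves show that the error term cannot be bounded independently of $\G$.

We turn to nonarithmetic groups. Let $E\subset\R$ be a totally real field of
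degree $d$, with ring of integers $\cO$ and embeddings $x\mapsto x^{(i)}$, the
first being the inclusion. Let $\G\subset\PSL_2(\cO)$ be a noncocompact lattice in
$\PSL_2(\R)$ with invariant trace field $E$. It is arithmetic exactly when $d=1$.
A \emph{modular embedding} of $\G$ is a tuple of holomorphic maps
$\varphi_i:\h\to\C\smallsetminus\R$ with $\varphi_1(z)=z$ and
$\varphi_i(\g z)=\g^{(i)}\varphi_i(z)$ for $\g\in\G$. Up to conjugacy, every
noncocompact triangle group \cite{CW} and every lattice Veech group \cite{Mo} has
a finite-index subgroup of this kind. We write $\G[N]$ for the subgroup of
elements congruent to $\pm1$ modulo $N$.

\begin{Thm}\label{thm:2}
Suppose that $\G$ has a modular embedding and $d\geq2$. For every prime $\ell$,
$$
\rank C(\G[\ell^k])=\bigl(1-O_{\G,\ell}(\ell^{-k})\bigr)\,h(\G[\ell^k]).
$$
\end{Thm}

The question of rationality for Galois Belyi curves is raised at the end of
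\cite{Bu}; see \cite{Ti} for recent work on the cusps of triangular modular
curves. Theorem \ref{thm:2} applies directly to the Hecke triangle groups of
signature $(2,q,\infty)$ with $q\geq5$ odd. It gives towers of Galois Belyi curves
on which the cusps are almost as independent as possible. Theorems 1 and 2 of
\cite{Bu}, together with the two theorems above, give the following
characterization.

\begin{cor}
Let $\G$ have a modular embedding, with $d\geq1$. The following are equivalent:
\begin{enumerate}
\item $C(\G[N])$ is finite for every $N$;
\item the Rademacher symbols of $\G[N]$ are rational for every $N$;
\item $d=1$ and $\G$ is a congruence subgroup of $\PSL_2(\Z)$.
\end{enumerate}
\end{cor}

The proofs attach to a unit one real number at each place, its local energy.
These numbers sum to zero by the product formula. For a unit on $\G\cap\G(N)$
that is new in a suitable sense, we show that the archimedean energy is
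negligible, and that the $p$-adic energies are negative up to a negligible error.
The negative part measures the failure of $q$-expansions to converge on the
$p$-adic unit disc. It is bounded away from zero by the unbounded denominators
theorem of Calegari, Dimitrov and Tang \cite{CDT}. In Theorem \ref{thm:2}, the
periods of a degenerating abelian variety take the place of that theorem.

\subsection{Acknowledgments.} The local energies are, up to sign and
normalization, N\'eron's local heights of a cuspidal divisor. K\"uhn \cite{Ku}
expressed the height of such a divisor through scattering constants and
contributions from bad primes, and this is the closest precedent for our method.
Balancing archimedean against $p$-adic radii of convergence is the idea of Borel
and Dwork that also underlies \cite{CDT}.

\section{{\bf Local energies of units}}\label{sec:energy}

We use \cite{KM} for the reduction of modular curves, and \cite{BPR,ABBR} for
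skeleta of Berkovich curves. A function on a metric graph is \emph{harmonic} if it
is continuous, affine on edges, and its outgoing slopes sum to zero at each
vertex. If $f$ is an invertible analytic function, then $\log|f|$ is harmonic on
the skeleton; this is the slope formula of \cite{BPR}.

\subsection{The tower and the product formula}

Fix $\G$ as in Theorem \ref{thm:1}, and let $T(z)=z+1$. Let $\Lambda_0$ be the
intersection of all subgroups of $\G(1)$ of index at most $[\G(1):\G]$. Choose a
multiple $n$ of $12$ with $T^n\in\Lambda_0$, and put
$$
\Lambda=\Lambda_0\cap\G(n),\qquad \Lambda_N=\Lambda\cap\G(N),\qquad
G_N=\G(1)/\Lambda_N,\qquad G=\varprojlim G_N.
$$
In this section $M$ and $N$ are multiples of $n$, and ``$M$ large'' means
sufficiently divisible. By Wohlfahrt's theorem \cite{Wo}, a congruence subgroup
whose cusp widths divide $n$ contains $\G(n)$. Hence $\Lambda\G(N)=\G(n)$, and the
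kernel $K$ of $G\to\SL_2(\widehat\Z)/\pm1$ is the finite group $\G(n)/\Lambda$.
Let $G(N)$ be the kernel of $G\to G_N$. The normal subgroups $G(n)$ and $K$ meet
trivially, so they commute, and $G(n)$ is identified with the principal congruence
subgroup of level $n$ of $\SL_2(\widehat\Z)$. The map $X_\Lambda\to X(n)$ is an
\'etale Galois cover with group $K$.

Let $\cF_N$ be the function field of $X_{\Lambda_N}$ over $\Qb$, embedded in
$\Qb((q^{1/N}))$ with $q=e^{2\pi iz}$. The union $\cF$ of these fields is Galois
over $\Qb(j)$, with group $G$ acting by $f\mapsto f|g$. Every unit of $\Lambda_N$
has a constant multiple in $\cF_N$, and from now on units lie in $\cF$.

An element $\sigma\in\mathrm{Gal}(\Qb/\Q)$ acts on $q$-expansions. It preserves
degrees and ramification over the $j$-line, and it preserves the function field of
each $X(N)$. So it preserves each $\cF_N$. It therefore induces an automorphism of
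$G$, defined by $(f|g)^\sigma=f^\sigma|g^\sigma$, which preserves $K$ and each
$G(N)$.

Let $\rho$ be the right regular representation on the real Hilbert space
$L^2(G)$, for the Haar probability measure. For a closed subgroup $H$, let $P_H$
be the projection on the $\rho(H)$-invariant vectors. For each place $v$ of $\Q$,
fix an extension of $|\cdot|_v$ to $\Qb$, taking the usual one for $v=\infty$. For
a unit $u$, write
$$
u|g=a_u(g)\,q^{m_u(g)}+\cdots,\qquad c_{u,v}(g)=-\log|a_u(g)|_v .
$$
The functions $m_u$ and $c_{u,v}$ are fixed by $\rho(T)$. The \emph{local energy}
of $u$ is
$$
R_v(u)=\langle m_u,c_{u,v}\rangle .
$$
If $u\in\cF_N$ and $\alpha(u)=\prod_{g\in G_N}a_u(g)^{Nm_u(g)}$, then
$R_v(u)=-\log|\alpha(u)|_v/(N|G_N|)$. Since $m_{u^\sigma}(g^\sigma)=m_u(g)$, we
have $\alpha(u^\sigma)=\alpha(u)^\sigma$. The product formula gives
\begin{equation}\label{product}
\sum_v\int R_v(u^\sigma)\,d\sigma=0,
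\end{equation}
where $d\sigma$ is the Haar probability measure.

Call a unit $u\in\cF_N$, with $M\mid N$, \emph{$M$-primitive} if its norms to
$\cF_N^K$ and to $\cF_M$ both equal $1$. This property is preserved by $G$ and by
Galois conjugation. It implies that every function $g\mapsto w(u|g)$, with
$w:\cF^\times\to\R$ a homomorphism, is killed by $P_K$ and by $P_{G(M)}$. The same
holds for $g\mapsto\log|(u|g)(z)|$.

\subsection{The archimedean place}

Let $\G_0$ be a cofinite Fuchsian group with fundamental polygon $\cD$, finite
generating set $\Omega$, and a scaling matrix $\sigma_a$ for each cusp $a$. Fix a
smooth cutoff $\chi(y)$ which is $0$ below the cuspidal zones and $1$ for large
$y$. Let $\mu$ be the hyperbolic measure.

\begin{lm}\label{lm:gap}
Let $V$ be a finite-dimensional orthogonal representation of $\G_0$ with
$\max_{\g\in\Omega}\|\g v-v\|\geq\kappa\|v\|$ for all $v$, where $\kappa>0$. Let
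$F:\h\to V$ be harmonic and equivariant, with
$F(\sigma_az)=2\pi y\,m_a+c_a$ up to an exponentially small error at each cusp.
Let $F_0$ be obtained from $F$ by subtracting $2\pi y\chi(y)m_a$ in each cuspidal
zone, and put $\|m\|^2=\sum\|m_a\|^2$. Then
$$
\|F_0\|_{L^2(\cD)}\ll\|m\|,\qquad \|c_a\|\ll\|m\|,
$$
with constants independent of $V$ and $F$.
\end{lm}

\begin{proof}
Put $\cE=\int_\cD\|\nabla F_0\|^2dx\,dy$. Let $v$ be the mean of $F_0$ on a fixed
compact truncation $\cD'$ of $\cD$, so that $\g v$ is its mean on $\g\cD'$. Apply
the Poincar\'e inequality on a ball containing $\cD'$ and $\Omega\cD'$. It gives
$\|\g v-v\|^2\ll\cE$ for $\g\in\Omega$, hence $\|v\|^2\ll\cE$, and then
$\int_{\cD'}\|F_0\|^2d\mu\ll\cE$. Hardy's inequality in $y$ extends this to the
cusps, so $\|F_0\|_2^2\ll\cE$. Green's formula gives
$\cE\leq\|F_0\|_2\|\Delta F_0\|_2\ll\|F_0\|_2\|m\|$, which proves the first bound.

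Take the mean of $F_0\circ\sigma_a$ over $0\leq x\leq1$ at a height where
$\chi=1$, and project it on the vectors fixed by the stabilizer of $a$. The result
is $c_a$. Averaging over a fixed range of heights gives the second bound.
\end{proof}

\begin{lm}\label{lm:decay}
Let $\g\in\G(1)\smallsetminus\langle T\rangle$ and $\eps>0$. For $M$ large, every
$\rho(T)$-invariant $m\in\ker P_{G(M)}$ satisfies
$|\langle\rho(\g)m,m\rangle|\leq\eps\|m\|^2$.
\end{lm}

\begin{proof}
Let $P_1,P_2$ be the projections on the vectors fixed by $t_1=T^n$ and by
$t_2=\g T^n\g^{-1}$. Then $|\langle\rho(\g)m,m\rangle|\leq\|P_2P_1m\|\,\|m\|$.
As $P_{G(M)}\to1$ strongly, it suffices to show that $P_1P_2P_1$ is compact. The
$G(n)$-module $L^2(G)$ embeds in a finite sum of copies of
$L^2(\SL_2(\widehat\Z))$. On the latter, $P_1P_2P_1$ is a tensor product of
contractions $A_p$, where $A_p$ is convolution with the law of
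$t_1^xt_2^yt_1^z$ for uniform $x,y,z\in\Z_p$.

The map $(x,y,z)\mapsto t_1^xt_2^yt_1^z$ is generically submersive. So the law is
absolutely continuous, and $A_p$ is compact. Let $c\neq0$ be the lower left entry
of $\g$, and suppose $p\nmid nc$. Conditionally on $y\in\Z_p^\times$, the law is
uniform on the matrices whose lower left entry is a unit, a set of measure
$p/(p+1)$. Hence $A_p$ has norm $O(1/p)$ on functions of mean zero. The tensor
product is therefore compact.
\end{proof}

\begin{prop}\label{prop:arch}
Let $\eps>0$. For $M$ large, every $M$-primitive unit satisfies
$|R_\infty(u)|\leq\eps\|m_u\|^2$.
\end{prop}

\begin{proof}
Write $m=m_u$ and $F(z)(g)=-\log|(u|g)(z)|$. Then $F$ is harmonic,
$F(\g z)=\rho(\g)F(z)$, and $F(z)=2\pi y\,m+c_{u,\infty}$ up to an exponentially
small error. Its values lie in $\ker P_{G(n)}$. By Bourgain and Varj\'u \cite{BV},
the congruence quotients of a finitely generated Zariski dense subgroup of
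$\SL_2(\Z)$ form an expander family. Applied to $\Lambda$, this gives a spectral
gap on $\ker P_{G(n)}$. Let $\cD$ be the standard fundamental domain. Lemma
\ref{lm:gap} then shows, for small $\eta>0$, that
\begin{equation}\label{L1}
\int_{\cD\cap\{y\leq1/\eta\}}\|F\|\,d\mu\ll\log(1/\eta)\,\|m\|.
\end{equation}
The function $f(z)=\langle F(z),m\rangle$ is harmonic and $1$-periodic, so
\begin{equation}\label{mean}
\int_0^1f(x+iy)\,dx=2\pi y\|m\|^2+R_\infty(u)\qquad\text{for all }y>0.
\end{equation}

Let $B=\{0\leq x<1,\ \eta\leq y\leq2\eta\}$, so that $\mu(B)=1/(2\eta)$. Let
$\Theta$ be the finite set of cosets $\langle T\rangle\g$ whose translates of
$\cD$ meet $B$. By Lemma \ref{lm:decay}, for $M$ large in terms of $\eta$, the
Gram matrix of the vectors $\rho(\g)^{-1}m$, $\g\in\Theta$, has norm at most
$2\|m\|^2$. Since $f(\g z)=\langle F(z),\rho(\g)^{-1}m\rangle$, we get
$$
\sum_{\g\in\Theta}f(\g z)^2\leq2\|m\|^2\|F(z)\|^2 .
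$$
For $z\in\cD$, counting bottom rows shows that $O(1/\eta)$ cosets satisfy
$\eta\leq\im\g z\leq2\eta$, and that none do if $\im z>1/\eta$. Folding $B$ into
$\cD$ and using Cauchy--Schwarz and \eqref{L1}, we obtain
$$
\int_B|f|\,d\mu\ll\eta^{-1/2}\log(1/\eta)\|m\|^2 .
$$
By \eqref{mean}, $|R_\infty(u)|\ll\eta^{1/2}\log(1/\eta)\|m\|^2$. Now take $\eta$
small.
\end{proof}

\subsection{The finite places}

Fix a prime $p$ and work over $\C_p$. A \emph{Gauss valuation} is an extension $w$
to $\cF$ of the Gauss valuation of $\Qb(j)$, normalized by $w=-\log|\cdot|_p$ on
$\Qb$. Fix one and put $b_u(g)=w(u|g)$. Another choice replaces $b_u$ by a right
translate.

By the theory of the Tate curve, $q^{1/n}$ is a coordinate on an open unit disc
$\D\subset X(n)^{\rm an}$, the component of $\{|j|>1\}$ containing $\infty$. Let
$W$ be its preimage in $X_\Lambda^{\rm an}$. The cusps in $W$ are the points
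$k\infty$ with $k\in K$. Let $K_p\subset K$ be the stabilizer of the component of
$W$ containing $\infty$.

\begin{prop}\label{prop:local}
There are constants $\delta_p,C_p>0$ such that every unit satisfies
$$
R_p(u)\leq-\delta_p\|(1-P_{K_p})m_u\|^2+C_p\|m_u\|\,\|b_u\|.
$$
\end{prop}

\begin{proof}
Fix a skeleton $\Sigma$ of $W$ minus its cusps. It is a finite graph with an
infinite ray towards each cusp. It also has finitely many open edges of finite
length, the \emph{outer ends}, which lead to points above the Gauss point. Every
component has an outer end.

For $k\in K$, let $\psi_k$ be the harmonic function on $\Sigma$ which tends to $0$
at the outer ends and has the form $-\delta_{kl}\log|q|+\lambda_{kl}$ along the
ray towards $l\infty$. Green's formula gives $\lambda_{kl}=\lambda_{lk}$. For
$k\neq l$, the maximum principle gives $\lambda_{kl}>0$ if $k^{-1}l\in K_p$, and
$\lambda_{kl}=0$ otherwise. Also $\sum_k\psi_k=-\log|q|$, so
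$\sum_k\lambda_{kl}=0$. Hence, for real numbers $x_k$,
\begin{equation}\label{form}
\sum_{k,l}\lambda_{kl}x_kx_l=-\frac12\sum_{k\neq l}\lambda_{kl}(x_k-x_l)^2 .
\end{equation}

Let $u\in\cF_N$, and write $m=m_u$ and $c=c_{u,p}$. For $g\in G$ put
$$
u_g=\prod_{0\leq i<N/n}u|gT^{ni}.
$$
This is a function on $X'\times_{X(n)}X_\Lambda$, where $X'$ is the modular curve
of $\langle T^n\rangle\G(N)$. The disc $\D$ lifts to $X'$, so $u_g$ is a
meromorphic function on $W$, invertible outside the cusps. Thus
$\psi^g=-\frac nN\log|u_g|$ is harmonic on $\Sigma$. Since $T^n$ commutes with
$K$, it equals $-m(gl)\log|q|+c(gl)$ along the ray towards $l\infty$.

The limit of $\psi^g$ at an outer end $e$ is
$\beta_e(g)=\frac nN\sum_iw_e(u|gT^{ni})$, for a Gauss valuation $w_e$ independent
of $g$. So $\|\beta_e\|\leq\|b_u\|$. The maximum principle, applied to
$\psi^g-\sum_km(gk)\psi_k$, gives
$$
\Bigl|c(gl)-\sum_k\lambda_{kl}m(gk)\Bigr|\leq\max_e|\beta_e(g)|.
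$$
Multiply by $m(gl)$, average over $l$ and $g$, and use \eqref{form}:
$$
R_p(u)\leq-\frac1{2|K|}\sum_{k\neq l}\lambda_{kl}\|\rho(k)m-\rho(l)m\|^2
+C_p\|m\|\,\|b_u\|.
$$
Finally, $\sum_{k\in K_p}\|\rho(k)m-m\|^2=2|K_p|\,\|(1-P_{K_p})m\|^2$.
\end{proof}

It remains to bound $b_u$. Write $N=p^rN'$ with $p\nmid N'$; here $N'\geq3$. By
\cite[\S13.7]{KM}, the Gauss valuations of $X(N)$ correspond to the components of
its special fibre. These are smooth Igusa curves indexed by
$\mathbb P^1(\Z/p^r)$, and each is stable under $\SL_2(\Z/N')$. Each maps to the
special fibre of $X(N')$, with a single point above every supersingular point.

\begin{prop}\label{prop:good}
There is a finite set $\cS$ of primes such that, for $p\notin\cS$, we have $K_p=1$
and $R_p(u)\leq0$ for every $M$ and every $M$-primitive unit $u$.
\end{prop}

\begin{proof}
For all but finitely many $p\nmid n$, the cover $X_\Lambda\to X(n)$ extends to a
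finite \'etale cover of the smooth model. It splits over the residue disc $\D$, so
$K_p=1$. Its pullback to $X(N')$ is smooth and proper with geometrically connected
generic fibre, so its special fibre is geometrically connected.

An Igusa curve over $X(N')$ has a fibre consisting of one point. It therefore
dominates no nontrivial connected \'etale cover of the special fibre of $X(N')$,
and the $K$-cover stays connected over it. So each Gauss valuation of $X(N)$
extends uniquely to $\cF_N$. Hence $b_u=P_Kb_u=0$, and Proposition
\ref{prop:local} applies.
\end{proof}

For the primes in $\cS$ we move a short distance into a supersingular disc. Let
$j_0\in\Qb$ be integral and unramified at $p$, with supersingular reduction. For
irrational $s\in(0,\frac12)$, let $w_s$ be an extension to $\cF$ of the valuation
given by the supremum norm on $|j-j_0|\leq p^{-s}$.

\begin{lm}\label{lm:open}
The stabilizer of $w_s$ in $G(n)$ has open projection to $\SL_2(\Z_p)$.
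\end{lm}

\begin{proof}
Choose $N'\in\{3,4\}$ prime to $p$. Let $L$ be the completion at $w_s$ of the
function field of $X(N')$, and let $H\subset\SL_2(\Z_p)$ be the image of its
absolute Galois group on the Tate module of the universal elliptic curve. It
suffices to show that $H$ is open.

Rescale the valuation so that $p$ has value $1$. The value group of $L$ is then
$\Q+\Z s/e$ for some $e\geq1$. The Hasse invariant has simple zeros. So in the
completed local ring at the supersingular point, $j-j_0$ is a unit times a power
of the Hasse invariant modulo $p$. Hence the Hasse invariant has value
$\theta=s/r$ for an integer $r\geq1$. The Newton polygon of multiplication by $p$
in the formal group has vertices $(1,1)$, $(p,\theta)$, $(p^2,0)$.

Let $x=(x_i)$ be a primitive vector of the Tate module, and let $v_i$ be the value
of the formal parameter at $x_i$. Put $\beta=\theta/(p^2-p)<\theta$. Then $v_1$ is
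$(1-\theta)/(p-1)$ or $\beta$. The Newton polygon of $[p](X)-x_i$ shows that
$$
v_{i+1}\in\{(v_i-\theta)/p,\ \beta,\ v_i/p^2\},\qquad v_{i+1}\leq v_i/p,
$$
and that $v_{i+1}=v_i/p^2$ if $v_i<\theta$. Write $v_i=a_i+b_i\theta$ with
$a_i,b_i\in\Q$. The coefficient $b_i$ is negative until the value $\beta$ occurs,
and after that it is divided by $p^2$ at each step. So it never vanishes, and
$b_i=bp^{-2i}$ with $b\neq0$ for large $i$.

Thus $L(x_i)/L$ has ramification index $\gg p^{2i}$, and the orbit $Hx$ has
positive measure in $\Z_p^2$. The Lie algebra $\mathfrak h$ of $H$ therefore
satisfies $\mathfrak hx=\Q_p^2$ for every $x\neq0$. It has dimension at least $2$
and fixes no line, so $\mathfrak h=\mathfrak{sl}_2$.
\end{proof}

\begin{prop}\label{prop:bad}
Let $p$ be a prime and $\eps>0$. For $M$ large, every $M$-primitive unit satisfies
$\|b_u\|\leq\eps\|m_u\|$.
\end{prop}

\begin{proof}
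The stabilizer of $w$ in $G$ surjects on its stabilizer in $G/K$, which contains
$\prod_{p'\neq p}\SL_2(\Z_{p'})$. Hence $w$ is fixed by a principal congruence
subgroup $A\subset G(n)$ of this product, and $A$ is normal in $G$. Choose $s$ as
above with $s\log p\leq\eps$, and let $H_s$ be the stabilizer of $w_s$. By Lemma
\ref{lm:open}, $AH_s$ is open. Take $M$ with $G(M)\subset AH_s$.

Let $u\in\cF_N$ be $M$-primitive. Let $u'$ be the product of the $u|a$ over the
image of $A$ in $G_N$, and let $\nu$ be the number of factors. Then
$b_{u'}=\nu b_u$ and $m_{u'}=\nu P_Am_u$. The function $g\mapsto w_s(u'|g)$ is
fixed by $A$ and by $H_s$, and is killed by $P_{G(M)}$. So it vanishes.

The $i$th elementary symmetric function $e_i$ of the $u'|g$, $g\in G_N$, is
therefore a polynomial in $j$ bounded by $1$ on $|j-j_0|\leq p^{-s}$. Its degree
is at most the sum $\mu_i$ of the $i$ largest values of $-m_{u'}$ on $G_N$. So its
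Gauss norm is at most $p^{s\mu_i}$. The sequence $\mu_i$ is concave. By the Newton
polygon, the sum of the $i$ largest values of $-b_{u'}$ is then at most
$(s\log p)\mu_i$. Both functions have total sum zero, so $-b_{u'}$ is majorized by
$-(s\log p)m_{u'}$. Karamata's inequality gives
$\|b_{u'}\|\leq(s\log p)\|m_{u'}\|$. Divide by $\nu$.
\end{proof}

\section{{\bf Proof of Theorem 1}}

The unbounded denominators theorem \cite[Theorem 1.0.1]{CDT} states that a modular
form for a finite-index subgroup of $\SL_2(\Z)$, holomorphic on $\h$ and with
expansion in $\Z[[q^{1/n}]]$, is modular for a congruence subgroup. We use it
once.

\begin{lm}\label{lm:CDT}
The groups $K_p^\sigma$, for $p\in\cS$ and $\sigma\in\mathrm{Gal}(\Qb/\Q)$,
generate $K$.
\end{lm}

\begin{proof}
Let $K'$ be the group they generate. It contains $K_p$ for every $p$, by
Proposition \ref{prop:good}. The ring of functions in $\cF_n^{K'}$ that are
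holomorphic on $\h$ is Galois stable, so it is spanned by functions $f$ with
rational coefficients. After scaling, we may assume that $f$ is integral over
$\Z[j]$. Then there is an integer $r$ such that, for every $p$, we have
$|f|_p\leq|j|_p^r=|q|_p^{-r}$ on $W$.

As $f$ is fixed by $K_p$, it descends from the component of $\infty$ to $\D$. So
$q^rf$ is a power series that converges and is bounded by $1$ on $\D$, and its
coefficients are $p$-integral. This holds for every $p$. With $\Delta$ the
discriminant form, we get $\Delta^rf\in\Z[[q^{1/n}]]$. By \cite{CDT}, $f$ is a
congruence function, so it is fixed by $K$. Such functions generate $\cF_n^{K'}$,
and hence $K'=K$.
\end{proof}

It follows that the element
$\sum_{p\in\cS}\delta_p\int(1-P_{K_p^\sigma})\,d\sigma$ of the group algebra
$\R[K]$ is positive definite on every nontrivial irreducible representation of
$K$. So it is at least some $\delta>0$ on $\ker P_K$. Let $u$ be $M$-primitive.
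All its Galois conjugates are $M$-primitive, and $\|m_{u^\sigma}\|=\|m_u\|$. Apply
Propositions \ref{prop:arch}, \ref{prop:local}, \ref{prop:good} and \ref{prop:bad}
to them. For $M$ large in terms of $\eps$, \eqref{product} gives
$$
0=\sum_v\int R_v(u^\sigma)\,d\sigma
\leq\Bigl(-\delta+\eps+\eps\sum_{p\in\cS}C_p\Bigr)\|m_u\|^2 .
$$
Taking $\eps$ small, we find an $M$ for which \emph{every $M$-primitive unit is
constant}.

Let $\cU$ be the torsion-free group of units in $\cF$ modulo constants, and put
$$
\pi(u)=u^{|K|}\Big/\prod_{k\in K}u|k .
$$
If $\pi(u)$ is constant, then $K$ acts on $u$ by a character, and $u$ is
congruence when this character is trivial. So the congruence units have finite
index in $\ker\pi$.

Now let $u'=\pi(u)\in\cF_N$ with $M\mid N$. The quotient of $u'^{[\cF_N:\cF_M]}$
by the norm of $u'$ to $\cF_M$ is $M$-primitive, hence constant. So $G(M)$ acts on
$u'$ by a continuous character. As an open subgroup of $\SL_2(\widehat\Z)$, the
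group $G(M)$ has finite abelianization. A fixed power map therefore embeds
$\pi(\cU)$ in the finitely generated group $U(\Lambda_M)$. Thus $\cU$ is finitely
generated modulo congruence units. Since $\cU$ contains every $U(\G\cap\G(N))$,
the first assertion follows.

Suppose that $N$ is divisible by the cusp widths of $\G$. Wohlfahrt's theorem
gives $\G\G(N)=\G^c$ and $(\G\cap\G(N))^c=\G(N)$. So $\G\cap\G(N)$ has index
$[\G^c:\G]$ in $\G(N)$, all its cusps have width $N$, and it has
$[\G^c:\G]\,h(\G(N))$ cusps. Its congruence units are those of $\G(N)$, which have
rank $h(\G(N))-1$ by Manin--Drinfeld. The remaining units contribute bounded rank,
so \eqref{rank} gives the formula. If $\G\neq\G^c$, the rank tends to infinity
with $N$. If $\G=\G^c$, the Manin--Drinfeld theorem applies. This proves Theorem
\ref{thm:1}. \qed

\section{{\bf Proof of Theorem 2}}

By \eqref{rank}, we must show that $\rank U(\G[\ell^k])\ll\ell^{-k}h(\G[\ell^k])$.
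We may pass to a subgroup of finite index. So we assume that $\G$ is a subgroup of
$\SL_2(\cO)$ whose elements are congruent to $1$ modulo $3\ell$. It is then
torsion-free, and its parabolic elements are unipotent. Put $Y=\G\backslash\h$ and
$Y_k=\G[\ell^k]\backslash\h$. We now write $G_k$ for the $\ell$-group
$\mathrm{Gal}(Y_k/Y)$, and $G=\varprojlim G_k$. The ramification indices at the
cusps divide $\ell^k$, so it suffices to prove
\begin{equation}\label{goal}
\rank U(\G[\ell^k])\ll|G_k|\,\ell^{-2k}.
\end{equation}

Since $E$ is the invariant trace field, Goursat's lemma shows that $\G$ is Zariski
dense in $\mathrm{Res}_{E/\Q}\SL_2$. Let $T_a$ generate the stabilizer of a cusp
$a$. The conjugates of $\log T_a$ span an ideal of $\mathfrak{sl}_2(E)$, hence all
of it. In particular, $G$ is open in $\SL_2(\cO\otimes\Z_\ell)$.

The tori $\C^d/(\cO+\cO\varphi(z))$ form an abelian scheme $A\to Y$, and $Y_k$ is
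a component of its scheme of level $\ell^k$ structures. The pair $(Y,A)$ is a
noncompact Kobayashi geodesic with $\Q$-irreducible monodromy. By M\"oller and
Viehweg \cite{MV}, it is defined over a number field $L$. We enlarge $L$ as
needed, and choose a local parameter $t_a$ over $L$ at each cusp $a$.

Move $a$ to $\infty$ by an element of $\SL_2(E)$. The scheme $A$ is totally
degenerate there. Its multiplicative periods are
$q_\nu=\exp(2\pi i\sum_i\nu^{(i)}\varphi_i)$, for $\nu$ in a lattice of $E$. We
use Mumford's uniformization at the boundary of the moduli space over $\Z$
\cite[\S\S4--5]{Ra}, \cite[Chapters III--IV]{FC}, in the following form. The
$q_\nu$ are Laurent series in $t_a$ with coefficients in $L$. At each finite place
they converge and are invertible on some punctured disc about $a$, independent of
$k$. Over this disc, each component of $Y_k$ is the cover obtained by adjoining
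$\ell^k$th roots of the $q_\nu$.

Given an embedding of $L$ in $\C_p$, let $\xi_a(s)\in Y^{\rm an}$ be the boundary
point of the disc $|t_a|\leq e^{-s}$. We take $s\geq s_0$, where $s_0$ is large
and $e^{-s_0}\notin p^\Q$. Lift this ray compatibly to all the $Y_k^{\rm an}$, and
call the lift $\tilde\xi_a(s)$. We take $T_a$ to generate the inertia group of the
cusp to which it leads.

\begin{lm}\label{lm:periods}
The point $\tilde\xi_a(s_0)$ is fixed by $T_a$. If $p=\ell$ and $s$ ranges over a
bounded interval, then $Y_k^{\rm an}$ has $O(|G_k|\ell^{-2k})$ points above
$\xi_a(s)$.
\end{lm}

\begin{proof}
Let $\mathcal H_s$ be the completed residue field at $\xi_a(s)$. If $q_\nu$ is an
$\ell^k$th power in $\mathcal H_{s_0}$, then comparing values shows that
$\ell^k\mid\ord q_\nu$. The element $T_a$ acts on $q_\nu^{1/\ell^k}$ through
$\ord q_\nu$. So the first assertion follows from Kummer theory.

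If $T_a(z)=z+\lambda$, then $\ord q_\nu=\Tr(\nu\lambda)$. Choose a period $q_1$ of
nonzero order. We claim that some period $q_2$ of order zero is nonconstant.
Otherwise $\sum\nu^{(i)}\varphi_i'=0$ whenever $\Tr(\nu\lambda)=0$, which forces
$\varphi_i'=\lambda^{(i)}/\lambda$. Each $\varphi_i$ is then an affine map
conjugating $\g$ to $\g^{(i)}$. So the squared traces are fixed by every embedding
of $E$, contrary to $d\geq2$.

Let $p=\ell$. The derivation $\partial=t_a\,d/dt_a$ has norm at most $1$ on
$\mathcal H_s$. If $q_1^xq_2^y$ is an $\ell^k$th power in $\mathcal H_s$, then
$$
|x\,\partial q_1/q_1+y\,\partial q_2/q_2|\leq\ell^{-k}.
$$
The two logarithmic derivatives are linearly independent power series. Comparing
two fixed coefficients shows that $\ell^{k-C}$ divides $x$ and $y$, with $C$
uniform for bounded $s$. So each point above $\xi_a(s)$ has local degree at least
$\ell^{2k-2C}$.
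\end{proof}

Let $u$ be a unit on $Y_k$ over $\Qb$. At a cusp $x$ above $a$, of ramification
index $e_x$, write $u=\alpha_xt_a^{m_x}+\cdots$. Here $\alpha_x$ is determined up
to a root of unity. For an embedding $\iota$ of $\Qb$ in $\C$ or $\C_p$, put
$$
\|u\|^2=\frac1{|G_k|}\sum_xe_xm_x^2,\qquad
R_\iota(u)=-\frac1{|G_k|}\sum_xe_xm_x\log|\iota\alpha_x| .
$$
Both are quadratic forms on $U(\G[\ell^k])\otimes\R$. The product formula
\eqref{product} holds for them, with the integral taken over the embeddings
$\iota$ above $v$.

Choosing a cusp $x_a$ above each $a$, we regard $m$ and $-\log|\iota\alpha|$ as
tuples of $T_a$-invariant functions $m_a,c_a\in L^2(G_k)$. Then
$\|u\|^2=\sum\|m_a\|^2$ and $R_\iota(u)=\sum\langle m_a,c_a\rangle$.

Let $V_k$ be the real span of the units with norm $1$ to $Y_{k_1}$, where $k_1$ is
fixed below. Its codimension is bounded. We extend $\log|u|$ to $V_k$ by
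linearity. At a finite place we put $F_a(s)(g)=-\log|u(g\tilde\xi_a(s))|$, with
$x_a$ the end of the lifted ray.

\begin{prop}\label{prop:tower}
There are constants $k_1,s_1,C$ and a finite set of primes $\cS\ni\ell$ such that
the following hold for all $k\geq k_1$ and $u\in V_k$.
\begin{enumerate}
\item If $\iota$ is archimedean, then $R_\iota(u)\leq C\|u\|^2$.
\item If $\iota$ lies above $p\notin\cS$, then $R_\iota(u)=0$.
\item If $\iota$ lies above $p\in\cS$, then
$\displaystyle R_\iota(u)+\sum_a\int_{s_1}^\infty\|F_a'(s)-m_a\|^2ds\leq C\|u\|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Up to isomorphism, the base change of the tower along $\iota$ depends only on
$\iota|_L$. So only finitely many towers occur in (1) and (3).

(1) The topological monodromy group of $A^\iota$ has $\ell$-adic closure $G$, so
it is Zariski dense in $\mathrm{Res}_{E/\Q}\SL_2$. By Salehi Golsefidy
\cite[Theorem 1]{SG}, if the Zariski closure of a finitely generated infinite
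subgroup of $\mathrm{GL}_r(\Z)$ has perfect identity component, then its
quotients modulo prime powers form an expander family. Apply Lemma \ref{lm:gap}
to $F(z)(g)=-\log|u(gz)|$. Replacing the Fuchsian parameter by $t_a$ changes
$c_a$ by a fixed multiple of $m_a$, so $\|c_a\|\ll\|u\|$.

(2) Suppose that $p\neq\ell$, and that the curve, its cusps and the parameters
$t_a$ have good reduction at $p$. By Grothendieck's specialization theorem
\cite[Expos\'e XIII]{SGA}, the $\ell$-group cover $Y_k$ also has good reduction.
Its cusps are disjoint sections with local parameters $t_a^{1/e_x}$. A constant
multiple of a unit is invertible on this model, and then $|\iota\alpha_x|=1$ for
all $x$.

(3) Over a finite subgraph of $Y^{\rm an}$, the map $Y_k^{\rm an}\to Y^{\rm an}$
is a harmonic morphism of finite graphs. It dilates each edge by the order of its
stabilizer \cite{ABBR}. In particular, paths lift. Define the energy of a function
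on a graph to be $|G_k|^{-1}$ times the integral of its squared slope. If
$\tilde\xi(s)$ lifts a segment of $Y^{\rm an}$ parametrized by length, and
$F(s)(g)=-\log|u(g\tilde\xi(s))|$, then the energy of $\log|u|$ above that segment
is $\int\|F'(s)\|^2ds$.

Choose $g_1,\dots,g_r\in G$ such that the $\mathrm{Ad}(g_i)\log T_a$ span the Lie
algebra of $G$. This condition is open, so it is guaranteed by the images of the
$g_i$ in some $G_{k_0}$. Join $\tilde\xi_a(s_0)$ to $g_i\tilde\xi_a(s_0)$ by a
path in $Y_{k_0}^{\rm an}$, and lift this path through the tower. After changing
$g_i$ within its class in $G_{k_0}$, the lift ends at $g_i\tilde\xi_a(s_0)$. Do
this for each $a$. Choose $s_1>s_0$ so that the projections of these paths avoid
the rays beyond $\xi_a(s_1)$. Let $\cE_0$ be the energy above the union of these
projections and the segments $\xi_a([s_0,s_1])$. This union does not depend on
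$k$.

By Cauchy--Schwarz, $\|\rho(g_i)F_a(s_0)-F_a(s_0)\|^2\ll\cE_0$. By Lemma
\ref{lm:periods}, $\rho(g_i)F_a(s_0)$ is fixed by $g_iT_a^{\Z_\ell}g_i^{-1}$. The
product of these $r$ groups contains a neighbourhood of $1$, and we choose $k_1$
so that it contains $\ker(G\to G_{k_1})$. Every element of this kernel moves
$F_a(s_0)$ by $O(\cE_0^{1/2})$. The average of $F_a(s_0)$ over the kernel is zero,
because $u\in V_k$. Hence $\|F_a(s_0)\|^2\ll\cE_0$, and therefore
$$
\kappa\sum_a\|F_a(s_1)\|^2\leq\cE_0
$$
for some $\kappa>0$ independent of $k$ and $u$.

For $S$ large in terms of $u$ we have $F_a(S)=Sm_a+c_a$. By Green's formula, the
total energy on a skeleton of $Y_k$, truncated above the points $\xi_a(S)$, is
$S\|u\|^2+R_\iota(u)$. So
$$
S\|u\|^2+R_\iota(u)\geq\cE_0+\sum_a\int_{s_1}^S\|F_a'\|^2ds .
$$
Substitute $\|F_a'\|^2=\|F_a'-m_a\|^2+2\langle m_a,F_a'\rangle-\|m_a\|^2$. This
gives
$$
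R_\iota(u)+\sum_a\int_{s_1}^S\|F_a'-m_a\|^2ds
\leq\sum_a\Bigl(2\langle m_a,F_a(s_1)\rangle-\kappa\|F_a(s_1)\|^2
-s_1\|m_a\|^2\Bigr).
$$
The right side is at most $(\kappa^{-1}-s_1)\|u\|^2$. Since there are finitely
many towers, $k_1$, $s_1$ and $C$ can be chosen uniformly.
\end{proof}

Put $r_k=\dim V_k$, and let $u_1,\dots,u_{r_k}$ be an orthonormal basis of $V_k$.
Let $\iota$ lie above $\ell$, and fix $s_2>s_1$. For almost every
$s\in[s_1,s_2]$, the vector $F_a'(s)$ is fixed by the stabilizer of
$\tilde\xi_a(s)$. The space of such vectors has dimension equal to the number of
points above $\xi_a(s)$. So by Lemma \ref{lm:periods}, the tuples $(F_a'(s))_a$
lie in a subspace of dimension at most $C'|G_k|\ell^{-2k}$, independent of $u$,
where $C'$ depends on $s_2$ but not on $k$. The sum of the squared distances from
$r_k$ orthonormal vectors to this subspace is at least
$r_k-C'|G_k|\ell^{-2k}$.

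Now sum the product formula over the $u_i$, and apply Proposition
\ref{prop:tower}:
$$
0\leq(|\cS|+1)Cr_k-(s_2-s_1)\bigl(r_k-C'|G_k|\ell^{-2k}\bigr).
$$
With $s_2=s_1+2(|\cS|+1)C$, we get $r_k\leq2C'|G_k|\ell^{-2k}$. This proves
\eqref{goal}, and with it Theorem \ref{thm:2}. \qed

\medskip
Our results concern towers, and do not decide whether a given $C(\G)$ is finite.
It would be of interest to know whether $C(\G)$ is infinite for almost all
subgroups of $\PSL_2(\Z)$ of large index. The present method would then require
control of a growing set of bad primes.

\end{document}
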